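\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\gM}{\mathfrak{M}}
\newcommand{\gN}{\mathfrak{N}}
\newcommand{\gL}{\mathfrak{L}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\rbar}{{\bar r}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\numberwithin{equation}{subsection}
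\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{para}[equation]{}

\begin{document}
\title{Breuil--M\'ezard multiplicities over ramified fields.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p>2$ and let $K/\Q_p$ be finite. Gee and Kisin proved the
Breuil--M\'ezard conjecture for two-dimensional potentially
Barsotti--Tate representations of $G_K$, leaving open the values of the
multiplicities when $K$ is ramified. We compute them for every residual
representation and every generic Serre weight. They are powers of $2$,
and can be read off from the set of predicted weights. For every $K$
and every non-Steinberg weight we prove a lower bound and characterise
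multiplicity one. Finally we compute a family of non-generic
multiplicities, and find that they count points on Fermat curves.
\end{abstract}
\maketitle
\tableofcontents

\section*{Overview.}

The Breuil--M\'ezard conjecture \cite{BM} expresses the Hilbert--Samuel
multiplicities of the special fibres of local deformation rings in
terms of finitely many integers $\mu_\sigma(\rbar)$, one for each Serre
weight. In dimension two these integers were constructed by Gee and
Kisin \cite{GK}, for all $p$-adic fields with $p>2$. Their construction
is global. It shows when the integers vanish, but they evaluate the
nonzero ones only for unramified fields and Fontaine--Laffaille
weights.

This paper is about the ramified case. We extend their evaluation to a
formula valid for generic weights over ramified fields, and we prove
two general results which need no bound on the ramification. We also
show that, not far outside the generic range, the multiplicities depend
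on the arithmetic of $p$.

\section{Introduction.}

Let $p>2$, and let $K/\Q_p$ be a finite extension with ramification
index $e$ and residue field $k$ of degree $f$. Put $\F=\overline{\F}_p$,
and let $\rbar:G_K\to\GL_2(\F)$ be continuous. We use the conventions
of \cite{GK}, and write $W(\rbar)$ for the set of predicted Serre
weights. The main theorem of \cite{GK} provides unique integers
$\mu_\sigma(\rbar)\ge0$ such that
\[
\mult(R^{\square,0,\tau}_\rbar/\varpi)=\sum_\sigma n_{0,\tau}(\sigma)\,\mu_\sigma(\rbar)
\]
for all inertial types $\tau$. Here $R^{\square,0,\tau}_\rbar$ is the
potentially Barsotti--Tate lifting ring, $\varpi$ is a uniformiser of
its coefficient ring, and $n_{0,\tau}(\sigma)$ is the multiplicity of
$\sigma$ in the reduction of the representation $\sigma(\tau)$ of
$\GL_2(\cO_K)$. The same theorem says that $\mu_\sigma(\rbar)\neq0$
exactly when $\sigma\in W(\rbar)$, and that the nonzero value is $1$ if
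$e=1$ and $\sigma$ is Fontaine--Laffaille regular.

Index the embeddings $\varsigma_i:k\to\F$ by $i\in\Z/f\Z$, with
$\varsigma_{i+1}^p=\varsigma_i$, and write
\[
\sigma=\bigotimes_i\bigl({\det}^{m_i}\otimes\Sym^{r_i-1}k^2\bigr)\otimes_{k,\varsigma_i}\F,
\qquad 1\le r_i\le p .
\]
The weight $\sigma$ is \emph{Steinberg} if all $r_i=p$. We call it
\emph{generic} if
\[
e\le r_i\le p-1-e\quad\text{for all }i.
\]
For $e=1$ this is precisely Fontaine--Laffaille regularity. Let
$\sigma[i,n]$ be obtained from $\sigma$ by replacing $(r_i,m_i)$ with
$(r_i+2n,m_i-n)$. If $\sigma$ is generic and $|n|\le(e-1)/2$, this is
again a Serre weight. Our first result is proved in
Section~\ref{sec:generic}.

\begin{ithm}\label{thmA}
Let $\rbar$ be arbitrary, and let $\sigma\in W(\rbar)$ be generic. For
each $i$ let $\kappa_i$ be the largest integer $n$ with
$0\le n\le (e-1)/2$ such that $\sigma[i,n]$ and $\sigma[i,-n]$ both lie
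in $W(\rbar)$. Then
\[
\mu_\sigma(\rbar)=2^{\sum_i\kappa_i}.
\]
\end{ithm}

For semisimple $\rbar$, the usual recipe for $W(\rbar)$
\cite[\S4.1]{GLS} involves integers $x_i\in[0,e-1]$, and we find
$\kappa_i=\min(x_i,e-1-x_i)$. For instance, if $f=1$ and $e=5$, the
multiplicities along a string of five generic weights are $1,2,4,2,1$.

There are no generic weights when $2e\ge p$. To treat all $K$ we attach
to $\sigma$ and $\rbar$ a projective $\F$-scheme $\cG_\sigma(\rbar)$,
which parameterises certain lattices in the \'etale $\varphi$-module of
$\rbar$ (Definition~\ref{def:lattice}). Each closed point $y$ has a
\emph{depth} $\kappa(y)\ge0$, given by the divisibility of its
Frobenius matrices. The next result is proved in
Section~\ref{sec:general}.

\begin{ithm}\label{thmB}
Let $K$ and $\rbar$ be arbitrary, and let $\sigma\in W(\rbar)$ be
non-Steinberg.
\begin{enumerate}
\item We have
\[
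\mu_\sigma(\rbar)\ge\sum_C\max_{y\in C}2^{\kappa(y)},
\]
where $C$ runs over the connected components of $\cG_\sigma(\rbar)$.
Equality holds if $\cG_\sigma(\rbar)$ is finite and reduced.
\item We have $\mu_\sigma(\rbar)=1$ if and only if $\cG_\sigma(\rbar)$
is a single reduced point, of depth $0$.
\item If $\rbar$ is semisimple, then
$\mu_\sigma(\rbar)\ge 2^{f(e-p-2)/2}$.
\end{enumerate}
\end{ithm}

One might hope that Theorem~\ref{thmA} is part of a combinatorial
formula for all weights, or at least for all weights with $r_i+e<p$,
where integral $p$-adic Hodge theory is simplest. In particular one
might expect that in this range the answer depends on $e$ and on the
exponents describing $\sigma$ and $\rbar$, but not on $p$. This is
false. Let $N_p(n)$ be the number of pairs $(x,y)\in\F^2$ such that
\[
x^n=y^n=1,\qquad 1+x+y=0,\qquad 1,x,y\text{ are distinct}.
\]

\begin{ithm}\label{thmC}
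Let $n\ge7$ be prime to $3$, and let $r\ge5n$. Suppose that $K/\Q_p$ is
totally ramified of degree $e=r+n+4$, and that $p>r+e$. Let
$\sigma=\Sym^{r-1}\F^2$. Let $\rbar$ be a sum of two characters whose
restrictions to inertia are $\omega^{-r-3}$ and $\omega^{-r-n}$, where
$\omega$ is the fundamental character of $K$ of niveau one. Then
\[
\mu_\sigma(\rbar)=2^n+16r-7n+10+\Bigl\lfloor\frac{n(n-1)}6\Bigr\rfloor+\frac{N_p(n)}6 .
\]
\end{ithm}

For fixed $n$ we have $N_p(n)=0$ for large $p$, because three complex
roots of unity with sum zero differ by cube roots of unity. On the
other hand $N_{521}(26)>0$, as $100^2\equiv101$ and
$100^{13}\equiv-1$ modulo $521$. So with $n=26$, $r=130$ and $e=160$,
the multiplicity for $p=521$ exceeds its value for all large primes.

If $p=mn+1$, then $m^2N_p(n)$ is the number of $\F_p$-points of the
Fermat curve $X^m+Y^m+Z^m=0$ at which $X^m,Y^m,Z^m$ are nonzero and
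distinct. Taking $m=12$ and $r=5n$, we see that any formula for all the
$\mu_\sigma(\rbar)$ must compute these point counts for all large
$p\equiv13,25\pmod{36}$. Taking $m$ large and using the Weil bound, we
get examples with $N_p(n)>0$ in which $r/e$ is arbitrarily close to $1$
and $e/p$ is arbitrarily small.

We do not obtain a closed formula for every non-generic weight, and we
do not treat Steinberg weights or $p=2$.

We now describe earlier work. For $K=\Q_p$ the multiplicities were
computed by Kisin \cite{KisFM} and Sander \cite{San}. Snowden
\cite{Sno} studied the singularities of ordinary deformation rings over
any $K$. Caraiani, Emerton, Gee and Savitt \cite{CEGS} identified
$\mu_\sigma(\rbar)$ with the multiplicity of an irreducible component
of a moduli stack, and their theorem is our starting point. For
unramified $K$ the singularities of these components are studied by
Kansal and Savoie \cite{KS}. The condition defining our lattices is the
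reduction of a structure theorem of Gee, Liu and Savitt \cite{GLS}.
Closely related moduli spaces for ramified $K$, and their models in the
affine Grassmannian, appear in work of Bartlett \cite{Bar1,Bar2}. The
method of resolving deformation spaces by spaces of lattices is due to
Kisin \cite{KisFlat} and Pappas--Rapoport \cite{PR}. As far as we know,
Theorems~\ref{thmA}--\ref{thmC} are new for ramified $K$.

The proofs are local. In \S\ref{sec:lattices} we construct a proper
birational cover of each component, whose singularities are those of a
product of affine Schubert varieties. The powers of $2$ are the
multiplicities of these varieties. For generic weights the cover is an
isomorphism, and a convexity argument in the Bruhat--Tits tree relates
the depth to $W(\rbar)$. In general the cover has large fibres. For the
lower bound we lift it to characteristic zero, using an Eisenstein
polynomial unrelated to $K$. On the generic fibre of this lift the
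singularities persist, while the fibres become points. For the
multiplicity one criterion we show that the canonical class of the
cover is relatively nef. Theorem~\ref{thmC} is proved in
\S\ref{sec:fermat}, by computing a normal cone.

\subsection{Notation}
Put $h=e-1$ and $d=ef$. If $B$ is a matrix over $\F((u))$, then $v(B)$
is the least valuation of an entry. Let $G^+$ be the group
$R\mapsto\GL_2(R[[u]])$, let $G_N$ be the kernel of reduction modulo
$u^N$, and let $I\subset G^+$ consist of the matrices which are lower
triangular modulo $u$.

We write $\mult$ for Hilbert--Samuel multiplicity. It is unchanged by
smooth morphisms, so it makes sense on algebraic stacks. For a closed
subscheme $Z\subset Y$, let $E(Z,Y)$ be the cycle of the exceptional
divisor in the blow-up of $Y$ along $Z$. Degrees of its proper
components are taken with respect to $\cO(1)$. These cycles are
compatible with proper birational pushforward. In particular, let
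$Y\to U$ be a proper birational morphism of reduced equidimensional
$\F$-schemes of finite type and positive dimension, with fibre $Z$ over
a closed point $x$. Then by \cite[\S\S4.2, 4.3]{Ful}
\begin{equation}\label{eq:segre}
\mult_xU=\deg E(Z,Y).
\end{equation}

\section{Lattices in \'etale $\varphi$-modules.}\label{sec:lattices}

\subsection{Schubert varieties}
For $s\ge0$ let $\mathbf S_s(R)$ be the set of $B\in M_2(R[[u]])$ with
$\det B\in u^sR[[u]]^\times$. The quotient
$S_s=G^+\backslash\mathbf S_s$ is a projective scheme over $\Z$. It
classifies the row spans of such matrices. If $a+b=s$, the point
$\diag(u^a,u^b)$ has an open neighbourhood consisting of the matrices
\begin{equation}\label{eq:chart}
\begin{pmatrix}\alpha&\beta\\ \gamma&\delta\end{pmatrix}
=\begin{pmatrix}u^a+\alpha'&\beta\\ \gamma&u^b+\delta'\end{pmatrix},
\qquad \alpha\delta-\beta\gamma=u^s,
\end{equation}
where $\alpha',\gamma$ are polynomials of degree $<a$ and
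$\beta,\delta'$ are polynomials of degree $<b$. Over an algebraically
closed field, the orbits of $G^+$ acting on the right are the loci
$v(B)=a$ for $0\le a\le s/2$, and they have dimension $s-2a$. The first
assertion of the next lemma is well known.

\begin{lem}\label{lem:schubert}
The scheme $S_s$ is flat over $\Z$, with normal integral geometric
fibres of dimension $s$. The multiplicity of a fibre at $B$ is
$2^{v(B)}$.
\end{lem}
\begin{proof}
We may take $B=\diag(u^a,u^b)$ with $a\le b$. The chart
\eqref{eq:chart} is cut out in $\A^{2s}$ by the $s$ coefficients of
\[
u^a\delta'+u^b\alpha'+\alpha'\delta'-\beta\gamma .
\]
The coefficients of $u^a,\dots,u^{s-1}$ have linear initial forms,
which say that $\delta'=-u^{b-a}\alpha'$. The other $a$ coefficients
are quadrics. If we add the $a$ equations $\alpha'=0$ to these $s$
forms, we obtain the locus $\alpha'=\delta'=0$, $u^a\mid\beta\gamma$.
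This is a union of linear spaces of dimension $s-a$. So the $s$ initial
forms are a regular sequence over every field.

It follows that $S_s$ is a flat local complete intersection over $\Z$,
and that the multiplicity is $2^a$. In each geometric fibre the open
orbit is smooth and connected, and its complement has codimension at
least $2$. Hence the fibre is normal and integral.
\end{proof}

\subsection{The stack of $\sigma$-lattices}
\begin{para}
For an $\F$-algebra $R$, let $\varphi$ be the $R$-linear endomorphism
$u\mapsto u^p$ of $R((u))$. An \emph{\'etale $\varphi$-module} is a
family $M=(M_i)_{i\in\Z/f\Z}$ of projective $R((u))$-modules of rank
two, with isomorphisms $\varphi^*M_{i-1}\cong M_i$. We treat these
isomorphisms as identifications. Let $\cR$ be the stack of \'etale
$\varphi$-modules \cite[\S5.4]{EG}.

Let $K_\infty$ be obtained from $K$ by adjoining a compatible system of
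$p$-power roots of a uniformiser. We write $M(\rbar)\in\cR(\F)$ for the
module attached to $\rbar|_{G_{K_\infty}}$ by Fontaine's covariant
equivalence.
\end{para}

\begin{defn}\label{def:lattice}
A \emph{$\sigma$-lattice} in $M$ is a family of projective
$R[[u]]$-lattices $u\gM_i\subset\gL_i\subset\gM_i$ in $M_i$, with
$\gM_i/\gL_i$ invertible over $R$, such that the lattices
\[
\gN_i=u^{-m_i}\bigl(\varphi^*\gM_{i-1}+u^{-r_i}\varphi^*\gL_{i-1}\bigr)
\]
satisfy $\gN_i\subset\gM_i$ and $\wedge^2\gN_i=u^h\wedge^2\gM_i$. Let
$\cY_\sigma$ be the stack of \'etale $\varphi$-modules with a
$\sigma$-lattice, and let $\cG_\sigma(\rbar)$ be the fibre of
$\cY_\sigma\to\cR$ over $M(\rbar)$. The \emph{depth} of
$y\in\cY_\sigma(\F)$ is
\[
\kappa(y)=\sum_i\max\{a:\gN_i\subset u^a\gM_i\}.
\]
\end{defn}

Call a basis $(x_i,y_i)$ of $\gM_i$ \emph{adapted} if
$\gL_i=\langle ux_i,y_i\rangle$. In adapted bases, the definition says
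that the matrices of $\varphi$ are
\[
A_i=B_i\Delta_i,\qquad B_i\in\mathbf S_h(R),\qquad
\Delta_i=u^{m_i}\diag(1,u^{r_i}).
\]
The depth is $\sum_iv(B_i)$. When only one weight is involved we twist
by a character, and assume that all $m_i=0$.

\begin{prop}\label{prop:Y}
The stack $\cY_\sigma$ is algebraic, of finite type, normal and
integral of dimension $d$. Its multiplicity at $y$ is $2^{\kappa(y)}$.
The morphism $\cY_\sigma\to\cR$ is representable and projective.
\end{prop}
\begin{proof}
We have $\cY_\sigma=[\mathbf S_h^f/I^f]$, where $g=(g_i)$ acts by
\[
B_i\longmapsto g_i^{-1}B_i\Delta_i\varphi(g_{i-1})\Delta_i^{-1}=g_i'B_i,
\qquad g_i'=g_i^{-1}A_i\varphi(g_{i-1})A_i^{-1}.
\]
The homomorphism $g\mapsto A_i\varphi(g)A_i^{-1}$ takes $G_l$ into
$G_{pl-r_i-h}$. Choose $N$ with $(p-1)N>r_i+h$ for all $i$. By
successive approximation, $g\mapsto g'$ is then a bijection of $G_N^f$
(compare \cite[\S2]{PR}). So $G_N^f$ acts freely, with the same orbits
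as for left multiplication, and
\begin{equation}\label{eq:presentation}
\cY_\sigma=\bigl[(G_N\backslash\mathbf S_h)^f\big/(I/G_N)^f\bigr].
\end{equation}
The scheme $G_N\backslash\mathbf S_h$ is a $G^+/G_N$-torsor over $S_h$.
The first two assertions now follow from Lemma~\ref{lem:schubert}, the
dimension being $f(h+1)=d$.

The stack of $\varphi$-stable lattices $(\gM_i)$ of bounded height is
projective over $\cR$ (\cite[\S2]{PR}, \cite[\S5.4]{EG}). Our stack is
closed in a product of $\PP^1$-bundles over it.
\end{proof}

\subsection{Multiplicities}
From now on $\sigma$ is non-Steinberg. We need two results from the
literature.

\begin{thm}[{\cite[\S\S3, 5, 6]{CEGS}}]\label{thm:CEGS}
There is an integral closed substack $\cZ_\sigma\subset\cR$, algebraic
of finite type and of dimension $d$, whose $\F$-points are the
$M(\rbar)$ with $\sigma\in W(\rbar)$. If $W(\rbar)$ contains some
non-Steinberg weight, then $\mu_\sigma(\rbar)$ is the multiplicity of
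$\cZ_\sigma$ at $M(\rbar)$, taken to be $0$ if
$M(\rbar)\notin\cZ_\sigma$.
\end{thm}

Let us explain how to read this off from \cite{CEGS}. The stacks there
lie in a stack of \'etale $\varphi$-modules with tame descent data,
which is $\cR$ by Galois descent. For a tame type $\tau$, there is a
closed substack with versal rings $R_\rbar^{\square,0,\tau}/\varpi$,
and its cycle is $\sum_\sigma n_{0,\tau}(\sigma)[\cZ_\sigma]$. Take
multiplicities at $M(\rbar)$. The reductions of the tame $\sigma(\tau)$
span the group generated by the non-Steinberg weights, so the resulting
equations identify the multiplicities with the $\mu_\sigma(\rbar)$.

\begin{thm}[{\cite[Theorem 2.4.1]{GLS}}]\label{thm:GLS}
If $\sigma\in W(\rbar)$, then $M(\rbar)$ has a $\sigma$-lattice.
\end{thm}

Indeed $\rbar$ has a crystalline lift of Hodge type $\sigma$. The cited
theorem says that, in suitable bases, the reduction of its
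Breuil--Kisin module has Frobenius matrices $B_i\diag(1,u^{r_i})$, where
$B_i$ is a product of invertible matrices and $e-1$ factors
$\diag(1,u)$.

\begin{prop}\label{prop:birational}
The morphism $\cY_\sigma\to\cR$ has image $\cZ_\sigma$, and
$\cY_\sigma\to\cZ_\sigma$ is birational.
\end{prop}
\begin{proof}
The image is closed and irreducible, of dimension at most $d$. It
contains $\cZ_\sigma$ by the two theorems above, so it equals
$\cZ_\sigma$. By properness it remains to find one fibre which is a
reduced point.

Call a $\sigma$-lattice over $\F$ \emph{ordinary} if the upper left
entry of each $B_i$ is a unit. Equivalently, $\varphi$ is not nilpotent
on $\bigoplus_i\gM_i/u$. This is a nonempty open condition. Since
$\varphi$ is topologically nilpotent on $\bigoplus_iu\gM_i$, an
eigenvector of $\varphi^f$ with nonzero eigenvalue lifts from $\gM_0/u$
to $\gM_0$. So an ordinary lattice has adapted bases with
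\[
B_i=\begin{pmatrix}a_i&b_i\\0&a_i'u^h\end{pmatrix},\qquad a_i,a_i'\in\F^\times .
\]
The function $\prod_ia_i'/a_i$ is regular and nonconstant on the
ordinary locus. Decomposable modules form a locus of dimension at most
$0$. We may therefore choose an indecomposable $M\in\cZ_\sigma(\F)$ all
of whose $\sigma$-lattices are ordinary with
$\prod_i a_i\ne\prod_i a_i'$. Fix one, with bases $(x_i,y_i)$ as above.

The module $M$ has only one $\varphi$-stable line. A module of rank one
has at most one lattice on which $\varphi$ has prescribed valuations.
So any other $\sigma$-lattice has adapted bases $(x_i,y_i+z_ix_i)$,
where
\begin{equation}\label{eq:z}
a_i\varphi(z_{i-1})-a_i'u^{r_i+h}z_i\in u^{r_i}\F[[u]].
\end{equation}
Suppose that the least valuation $l$ of the $z_i$ is at most $0$, and
is attained by $z_{i-1}$. Then the left side of \eqref{eq:z} has
valuation $pl\le0$, which is impossible. Thus all $z_i\in u\F[[u]]$,
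and the two $\sigma$-lattices coincide.

A tangent vector to the fibre changes the bases by $1+\epsilon\eta_i$,
where $\eta_i\in M_2(\F((u)))$ is taken modulo the Lie algebra of $I$.
The conditions are that
\[
B_i\Delta_i\varphi(\eta_{i-1})\Delta_i^{-1}-\eta_iB_i
\quad\text{and}\quad
\varphi(\operatorname{tr}\eta_{i-1})-\operatorname{tr}\eta_i
\]
are integral. Let $w_i$ be the lower left entry of $\eta_i$. Then
$a_iw_i-a_i'u^{r_i+h}\varphi(w_{i-1})$ is integral. This operator is
bijective on $\F[[u]]^f$. It is injective on $\F((u))^f$, as one sees
from leading coefficients and $\prod a_i\neq\prod a_i'$. So the $w_i$
are integral, and we may take them to be zero.

The upper left entries $t_i$ then have $\varphi(t_{i-1})-t_i$ integral,
so they are integral. The same holds for the traces. We may thus take
the diagonal of each $\eta_i$ to be zero. The upper right entries now
satisfy \eqref{eq:z}, so the tangent vector vanishes.
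\end{proof}

\begin{para}\label{para:chart}
Suppose that $\sigma\in W(\rbar)$. Choose a smooth morphism
$U\to\cZ_\sigma$ from an equidimensional scheme of finite type, with a
closed point $x$ over $M(\rbar)$. Put
$Y=U\times_{\cZ_\sigma}\cY_\sigma$. Then $Y\to U$ is projective and
birational, its fibre over $x$ is $\cG_\sigma(\rbar)$, and
$\mult_xU=\mu_\sigma(\rbar)$.
\end{para}

\begin{cor}\label{cor:segre}
We have $\mu_\sigma(\rbar)=\deg E(\cG_\sigma(\rbar),Y)$. If
$\cG_\sigma(\rbar)$ is finite and reduced, then
$\mu_\sigma(\rbar)=\sum_{y\in\cG_\sigma(\rbar)}2^{\kappa(y)}$.
\end{cor}
\begin{proof}
Combine \eqref{eq:segre} with Proposition~\ref{prop:Y}.
\end{proof}

\section{Generic weights.}\label{sec:generic}

\subsection{Uniqueness of lattices}
\begin{lem}\label{lem:unique}
Let $M$ be an \'etale $\varphi$-module over an $\F$-algebra $R$.
\begin{enumerate}
\item There is at most one family of lattices with
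$u^{p-2}\gM_i\subset\varphi^*\gM_{i-1}\subset\gM_i$.
\item If $\sigma$ is generic, then $M$ has at most one
$\sigma$-lattice.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Work locally on $R$. Suppose that two families have Frobenius
matrices $A_i,A_i'$ and transition matrices $g_i$. Then
$\varphi(g_{i-1})=A_i^{-1}g_iA_i'$. If $l$ is the largest order of a
pole of the $g_i$, we get $pl\le l+p-2$, so $l\le0$. By symmetry the
families agree.

(2) Take $m_i=0$. Since $r_i+h\le p-2$, the $\gM_i$ are unique by (1).
Since $r_i>h$, we have $u^{r_i}\gM_i\subset u\gN_i$. Looking at an
adapted basis, we deduce that
$\gL_{i-1}=\{x\in\gM_{i-1}:\varphi(x)\in u^{r_i}\gM_i\}$.
\end{proof}

\subsection{Changing the weight}
\begin{para}\label{para:tree}
Let $M\in\cR(\F)$. Homothety classes of lattices in $M_i$ are the
vertices of a tree, and $\varphi^*$ embeds the tree of $M_{i-1}$ in
that of $M_i$, multiplying distances by $p$. A pair
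$(\gM_{i-1},\gL_{i-1})$ gives an edge. The vertex $\gN_i$ lies on the
image of this edge, at distance $r_i$ from $\varphi^*\gM_{i-1}$.

Suppose that the determinant condition of
Definition~\ref{def:lattice} holds. Then
$\dist(\gM_i,\gN_i)=h-2v(B_i)$. So the remaining condition is
$\dist(\gM_i,\gN_i)\le h$.
\end{para}

\begin{lem}\label{lem:change}
Let $\sigma$ be generic, and let $\sigma'=\sigma[i,n]$ with
$|n|\le h/2$. Suppose that $M\in\cR(\F)$ has a $\sigma$-lattice
$(\gM,\gL)$ and a $\sigma'$-lattice $(\gM',\gL')$. Then $(\gM,\gL)$ is
also a $\sigma'$-lattice.
\end{lem}
\begin{proof}
Write $r_j'$ and $\gN_j'$ for the data attached to $\sigma'$ and
$(\gM',\gL')$. Note that $1\le r_i'\le p-2$. The determinant conditions
for $\sigma$ and $\sigma'$ are the same. They force
$\wedge^2\gM_j=\wedge^2\gM_j'$, so the distances
$\delta_j=\dist(\gM_j,\gM_j')$ are even.

Let $\gN''$ be the vertex on the image of the edge
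$(\gM_{i-1},\gL_{i-1})$ at distance $r_i'$ from $\varphi^*\gM_{i-1}$.
We must show that $\dist(\gM_i,\gN'')\le h$. For every $j$ we have
\begin{equation}\label{eq:tree}
p\delta_{j-1}-r_j-r_j'\le\dist(\gN_j,\gN_j')\le 2h+\delta_j .
\end{equation}
Here $2h+r_j+r_j'$ is at most $2p-4$ if $j\ne i$, and at most $2p-4+h$
if $j=i$. Considering the largest $\delta_j$, we find that all
$\delta_j\le2$. Then \eqref{eq:tree} gives $\delta_{j-1}=0$ for
$j\ne i$.

Suppose first that $\delta_{i-1}=0$, so that $\gM=\gM'$. If
$\gL_{i-1}=\gL_{i-1}'$, then $\gN''=\gN_i'$ and we are done. Otherwise
$r_i+r_i'=\dist(\gN_i,\gN_i')\le2h<2r_i$. Thus $r_i'<r_i$, and $\gN''$
lies between $\gN_i$ and $\gN_i'$. Balls in a tree are convex, so the
claim follows.

Suppose next that $\delta_{i-1}=2$. Then \eqref{eq:tree} gives
$r_i'>r_i$ and $\dist(\gN_i,\gN_i')\le 2e<p$. The second inequality
forces both $\gL_{i-1}$ and $\gL_{i-1}'$ to be the midpoint of
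$\gM_{i-1}$ and $\gM_{i-1}'$. Hence $\gN''$ lies between $\gN_i$ and
$\gN_i'$, at distance $2(p-r_i')\ge2$ from $\gN_i'$. It therefore lies
on the path from $\gM_i$ to $\gN_i$, or on the path from $\gM_i$ to
$\gN_i'$. These have lengths at most $h$ and $h+2$. In both cases
$\dist(\gM_i,\gN'')\le h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
By Theorem~\ref{thm:GLS} and Lemma~\ref{lem:unique}, the scheme
$\cG_\sigma(\rbar)$ is a reduced point $(\gM,\gL)$. So
Corollary~\ref{cor:segre} gives
$\mu_\sigma(\rbar)=2^{\sum_iv(B_i)}$.

Let $|n|\le h/2$. By Theorem~\ref{thm:CEGS} and
Proposition~\ref{prop:birational}, we have $\sigma[i,n]\in W(\rbar)$ if
and only if $M(\rbar)$ has a $\sigma[i,n]$-lattice. By
Lemma~\ref{lem:change}, this holds if and only if $(\gM,\gL)$ is one,
that is, if and only if $B_i\diag(u^n,u^{-n})$ is integral. This is
true for both $n$ and $-n$ exactly when $|n|\le v(B_i)$. As
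$v(B_i)\le h/2$, we get $\kappa_i=v(B_i)$.
\end{proof}

\begin{rem}
For semisimple $\rbar$, the recipe of \cite[\S4.1]{GLS} exhibits a
$\sigma$-lattice in which $B_i$ is a monomial matrix, with entries of
valuations $x_i$ and $h-x_i$. This gives the value
$\kappa_i=\min(x_i,h-x_i)$ stated in the introduction.
\end{rem}

\section{Arbitrary weights.}\label{sec:general}
In this section $K$ is arbitrary, and $\sigma\in W(\rbar)$ is
non-Steinberg with all $m_i=0$. We write $\cG=\cG_\sigma(\rbar)$. The
case of equality in Theorem~\ref{thmB}(1) is
Corollary~\ref{cor:segre}. The remaining assertions are
Proposition~\ref{prop:lower}, Corollary~\ref{cor:growth} and
Proposition~\ref{prop:one}.

\subsection{A lift to characteristic zero}
\begin{para}\label{para:lift}
Choose a point $y_C$ of maximal depth in each connected component $C$
of $\cG$. Let $\cO$ be the ring of integers in a finite extension of
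$\Q_p$, with uniformiser $\varpi$. Assume that $\cO$ contains $W(k)$, a
primitive $p$th root of unity $\zeta$, and an element $z$ with
$z^{2p}=p$. Assume also that $\rbar$ and the $y_C$ are defined over
$\cO/\varpi$, and work over this field. Put
\[
D_i=\prod_{j=0}^{r_i-1}(u-\zeta^jz).
\]
This polynomial divides $\varphi(u-z^p)=u^p-z^p$.

For an $\cO$-algebra in which $p$ is nilpotent, we modify
Definition~\ref{def:lattice} by requiring
\begin{gather*}
(u-z^p)\gM_i\subset\gL_i,\qquad
\gN_i=\varphi^*\gM_{i-1}+D_i^{-1}\varphi^*\gL_{i-1}\subset\gM_i,\\
\wedge^2\gN_i=(u+z)^h\wedge^2\gM_i .
\end{gather*}
This defines a formal stack $\widehat\cY$ over $\cO$ with special fibre
$\cY_\sigma$. The Frobenius matrices are now $B_i\diag(1,D_i)$, where
$B_i$ lies in $\mathbf S_h$ formed with the variable $u+z$. Modulo any
power of $\varpi$, the proof of \eqref{eq:presentation} applies for
large $N$. So $\widehat\cY$ is smoothly equivalent to the $\varpi$-adic
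completion of $S_{h,\cO}^f$.
\end{para}

\begin{para}
The determinant $D_i(u+z)^h$ divides the $e$th power of the Eisenstein
polynomial $u^{2p}-p$. Thus $(\gM_i)$ is a Breuil--Kisin module of
height at most $e$ for this polynomial. The category of \'etale
$\varphi$-modules does not depend on the Eisenstein polynomial, so we
may use the following two results.
\begin{itemize}
\item The framed deformations of $M(\rbar)$ of height at most $e$ are
represented by a complete Noetherian local $\cO$-algebra $R$
\cite{Kim}.
\item The Breuil--Kisin lattices of height at most $e$ in the universal
deformation are represented by a projective $R$-scheme. Its map to
$\Spec R$ becomes a closed immersion after inverting $p$
\cite[(1.5.1), (1.6.4)]{KisPST}.
\end{itemize}
By formal GAGA, the lattices of \ref{para:lift} are then also
represented by a projective $R$-scheme $Y_R$, with closed fibre $\cG$.
Its completed local rings at closed points are formally smooth over
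$\widehat\cY$, of relative dimension $4$. So $Y_R$ is $\cO$-flat and
normal, of dimension $d+5$.

The map $Y_R[1/p]\to\Spec R[1/p]$ is a closed immersion. To see this we
need only recover $\gL$ from $\gM$. On $Y_R$, Frobenius gives a map of
vector bundles
\[
\gM_{i-1}/(u-z^p)=\varphi^*\gM_{i-1}/(u-z)\to\gN_i/(u-z)\to\gM_i/(u-z).
\]
The first arrow has constant rank one, and its kernel is the line
defined by $\gL_{i-1}$. The second has determinant $(2z)^h$ up to a
unit. So after inverting $p$, this line is the kernel of the composite.
\end{para}

\begin{prop}\label{prop:lower}
We have $\mu_\sigma(\rbar)\ge\sum_C2^{\kappa(y_C)}$.
\end{prop}
\begin{proof}
The ring $\Gamma(Y_R,\cO_{Y_R})$ is finite over $R$. It is a product
$\prod_CA_C$ of complete normal local domains, and its generic fibre is
$Y_R[1/p]$. The divisor of $\varpi$ is compatible with proper
birational pushforward. Hence the $(d+4)$-dimensional cycle of
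$\prod_CA_C/\varpi$ on $\Spec R$ is the pushforward of $[Y_R/\varpi]$.

Let $R_\sigma$ be the framed versal ring of $\cZ_\sigma$ at $M(\rbar)$.
Then $Y_R/\varpi$ is the base change of $\cY_\sigma$ along the flat map
$\Spec R_\sigma\to\cZ_\sigma$. By Proposition~\ref{prop:birational},
its pushforward is $[\Spec R_\sigma]$. Taking multiplicities with
respect to $\m_R$, we find
\[
\mu_\sigma(\rbar)=\sum_C\mult(\m_R,A_C/\varpi)\ge\sum_C\mult(A_C/\varpi)\ge\sum_C\mult(A_C).
\]

At $y_C$, write $B_i=g_i\diag(u^{a_i},u^{h-a_i})g_i'$, with
$a_i=v(B_i)$ and $g_i,g_i'\in G^+(\cO/\varpi)$. Lift $g_i$, $g_i'$ and
the framing to $\cO$, and replace $u$ by $u+z$ in the diagonal factor.
This gives an $\cO$-point of $Y_R$ through $y_C$. Let
$\mathfrak p\subset A_C$ be the corresponding prime.

Then $(A_C)_{\mathfrak p}$ is a local ring of $Y_R[1/p]$. By
\ref{para:lift}, and Lemma~\ref{lem:schubert} in characteristic zero,
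its multiplicity is $2^{\sum_i a_i}=2^{\kappa(y_C)}$. The multiplicity
of a complete local domain does not increase under localisation
\cite[(40.1)]{Nag}. So $\mult(A_C)\ge2^{\kappa(y_C)}$.
\end{proof}

\begin{cor}\label{cor:growth}
If $\rbar$ is semisimple, then $\mu_\sigma(\rbar)\ge2^{f(e-p-2)/2}$.
\end{cor}
\begin{proof}
We may assume that $e\ge p+2$. The module $M(\rbar)$ has bases in which
$\varphi$ is monomial. These give apartments in the trees of
\ref{para:tree}, permuted by $\varphi^*$. The $f$th iterate of
$\varphi^*$ acts on each as an affine map of slope $\pm p^f$. So there
are real points $o_i$ in these apartments with
$\varphi^*(o_{i-1})=o_i$.

Choose an edge containing $o_i$. One of its ends is represented by a
lattice $\gM_i$ with the same determinant as in some fixed
$\sigma$-lattice. Let the other end define $\gL_i$. The determinant
condition then holds. Both $o_i$ and $\gN_i$ lie on the image of the
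previous edge, which has length $p$. Hence
$\dist(\gM_i,\gN_i)\le p+1\le h$. We have found a $\sigma$-lattice with
$2v(B_i)\ge e-p-2$ for all $i$, and Proposition~\ref{prop:lower}
applies.
\end{proof}

\subsection{Multiplicity one}
Let $Y\to U$ be as in \ref{para:chart}. The points of depth $0$ form a
smooth open subscheme $Y^\circ\subset Y$.

\begin{lem}\label{lem:nef}
Let $C$ be a smooth proper connected curve, with a map to $Y^\circ$
whose image in $U$ is a point. Then $K_Y\cdot C\ge0$.
\end{lem}
\begin{proof}
The module $M$ is constant along $C$. For a family of lattices
$\mathfrak P$ in $M_i$, let $\deg\mathfrak P$ be the degree of the
vector bundle $\mathfrak P/\mathfrak P_0$, where $\mathfrak P_0$ is any
small constant lattice. This is a subbundle of a trivial bundle, so
$\deg\mathfrak P\le0$. We have $\deg u\mathfrak P=\deg\mathfrak P$ and
$\deg\varphi^*\mathfrak P=p\deg\mathfrak P$.

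Put $a_i=-\deg\gM_i\ge0$ and $b_i=-\deg\gL_i\ge0$. The line bundles
$\gM_i/\gL_i$ and $\gL_i/u\gM_i$ have degrees $b_i-a_i$ and $a_i-b_i$.
The bundle $\gN_i/\varphi^*\gM_{i-1}$ is filtered by $r_i$ copies of
$\gL_{i-1}/u\gM_{i-1}$. So the degree of $\gM_i/\gN_i$ is
\[
\nu_i=-a_i+(p-r_i)a_{i-1}+r_ib_{i-1}.
\]

In depth $0$ the matrices $B_i$ form a single double coset of $G^+$.
Its tangent space is $\End\gM_i+\End\gN_i$, and the Lie algebra of $I$
is $\End\gM_i\cap\End\gL_i$. By \eqref{eq:presentation}, the class of
the tangent complex of $\cY_\sigma$ is the sum over $i$ of the classes
of
\begin{align*}
\End\gM_i/(\End\gM_i\cap\End\gL_i)&\cong\Hom(\gL_i/u\gM_i,\gM_i/\gL_i),\\
(\End\gM_i+\End\gN_i)/\End\gM_i&\cong\Hom_{\cO_C[u]}(\gM_i/\gN_i,u^{-h}\gN_i/\gM_i).
\end{align*}
The first has degree $2(b_i-a_i)$. In the second, the two arguments are
invertible $\cO_C[u]/u^h$-modules, of degrees $\nu_i$ and $-\nu_i$ as
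vector bundles. So it has degree $-2\nu_i$. The relative canonical
bundle of $Y\to\cY_\sigma$ comes from $U$, and is trivial on $C$.
Therefore
\[
K_Y\cdot C=2\sum_i(\nu_i+a_i-b_i)=2\sum_i\bigl((p-r_{i+1})a_i+(r_{i+1}-1)b_i\bigr)\ge0.
\qedhere
\]
\end{proof}

\begin{prop}\label{prop:one}
We have $\mu_\sigma(\rbar)=1$ if and only if $\cG$ is a reduced point
of depth $0$.
\end{prop}
\begin{proof}
One direction is Corollary~\ref{cor:segre}. Suppose that
$\mu_\sigma(\rbar)=1$. Then $U$ is smooth at $x$ \cite[(40.6)]{Nag},
and $\cG\subset Y^\circ$ by Proposition~\ref{prop:lower}. After
shrinking $U$, we may assume that $U$ is smooth and that $Y=Y^\circ$.

The divisor of the Jacobian of the birational map $Y\to U$ is effective
and exceptional. By Lemma~\ref{lem:nef} it is relatively nef. So it is
zero, by the negativity lemma \cite[Lemma 3.39]{KM}. Thus $Y\to U$ is
\'etale, proper and birational, and hence an isomorphism.
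\end{proof}

\section{Fermat curves.}\label{sec:fermat}

\subsection{A local model}
Suppose that $f=1$, that $\sigma=\Sym^{r-1}\F^2$, and that $r+e<p$. Let
\[
\widetilde X=\{(A,\ell)\in S_{r+h}\times\PP^1: A\ell\equiv0\bmod u^r\},
\]
and let $X$ be its reduced image in $S_{r+h}$. Then $\widetilde X$ is
an $S_h$-bundle over $\PP^1$. The map $\widetilde X\to X$ is
birational, being an isomorphism where $v(A)=0$.

\begin{lem}\label{lem:model}
Suppose that $\sigma\in W(\rbar)$, and that $M(\rbar)$ has a Frobenius
matrix $A_0\in\mathbf S_{r+h}(\F)$ whose class lies in $X$. Then
$\mu_\sigma(\rbar)=\mult_{A_0}X$.
\end{lem}
\begin{proof}
Consider the stack of lattices $\gM$ whose Frobenius matrix lies in
$\mathbf S_{r+h}$. Since $r+h\le p-2$, its map to $\cR$ is a proper
monomorphism by Lemma~\ref{lem:unique}(1), hence a closed immersion.
The argument for \eqref{eq:presentation} works with $N=1$, and
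identifies this stack with $[(G_1\backslash\mathbf S_{r+h})/\GL_2]$. By
Proposition~\ref{prop:birational}, the preimages of $\cZ_\sigma$ and of
$X$ in $G_1\backslash\mathbf S_{r+h}$ have the same points. Both are
reduced, so they are equal.
\end{proof}

\begin{rem}
Take $r=e-1\ge1$, with $\rbar$ scalar and $A_0=u^r$. In the chart
\eqref{eq:chart}, $X$ consists of the matrices $u^r+A'$, where $A'$ has
degree $<r$, has trace zero, and kills a constant line. This is the
cone over $\PP^1\times\PP^{r-1}$, embedded by $\cO(2,1)$. So
$\mu_\sigma(\rbar)=2(e-1)$, and the lower bound on $r_i$ in
Theorem~\ref{thmA} cannot be relaxed. The upper bound cannot be relaxed
either, already for $K=\Q_p$ \cite{San}.
\end{rem}

\begin{para}\label{para:coords}
From now on we assume the hypotheses of Theorem~\ref{thmC}, so that
$h=r+n+3\ge6n$. The recipe for $W(\rbar)$, with $x=3$, shows that
$\sigma\in W(\rbar)$. The Frobenius matrix of $M(\rbar)$ has the same
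class as $A_0=\diag(u^{r+3},u^{r+n})$. The fibre of $\widetilde X$ over
$A_0$ is all of $\PP^1$. By Lemma~\ref{lem:model} and \eqref{eq:segre},
\[
\mu_\sigma(\rbar)=\deg E(\PP^1,\widetilde X).
\]
Call a component of this cycle \emph{horizontal} if it dominates
$\PP^1$, and \emph{vertical} otherwise.

Use the chart \eqref{eq:chart} at $A_0$, and let $\ell$ be spanned by
${}^t(-c,1)$. For $c\neq\infty$, the scheme $\widetilde X$ is given by
\begin{equation}\label{eq:Xtilde}
\beta=c\alpha+u^r\beta^*,\qquad\delta=c\gamma+u^r\delta^*,\qquad
\alpha\delta^*-\beta^*\gamma=u^h,
\end{equation}
where $\deg\beta^*<n$ and $\delta^*$ is monic of degree $n$. Over $A_0$
we have $\beta^*=-cu^3$ and $\delta^*=u^n$.
\end{para}

\subsection{The horizontal components}
\begin{lem}\label{lem:horizontal}
All vertical components lie over $c=0$. The horizontal part of
$E(\PP^1,\widetilde X)$ has degree $16r-8n+12$.
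\end{lem}
\begin{proof}
For $c\neq0$, including $c=\infty$, the point $(A_0,\ell)$ lies in the
stratum $v(B)=3$ of the $S_h$-bundle $\widetilde X$. The strata of
$S_h$ are orbits. So $\widetilde X$ is \'etale locally the product of
this smooth stratum and a slice, and the normal cone is flat over
$\PP^1\setminus\{0\}$. This proves the first assertion.

Let $c\ne0,\infty$. Put $\beta''=\beta^*+cu^3$ and
$\delta''=\delta^*-u^n$, so that $\delta'=c\gamma+u^r\delta''$. The
last equation of \eqref{eq:Xtilde} becomes
\[
(u^n\alpha'+u^3\delta')+(\alpha'\delta''-\beta''\gamma)=0 .
\]
The coefficients of $u^3,\dots,u^{h-1}$ have independent linear initial
forms. They say that $\delta'=-u^{n-3}\alpha'$, which implies
$u^3\mid\gamma$. Modulo these forms, the other three equations say that
$u^3\mid\alpha'\delta''$. Together they are a regular sequence, so they
define the normal cone.

Its components are the vector bundles $N_j$, for $0\le j\le3$, given in
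the coordinates of \eqref{eq:chart} by
\[
u^j\mid\alpha',\quad\delta'=-u^{n-3}\alpha',\quad
\beta\equiv c\alpha'\bmod u^r,\quad
\gamma\equiv c^{-1}\delta'\bmod u^{r+3-j}.
\]
Their multiplicities sum to $8$, and are symmetric under
$j\mapsto3-j$.

The closure of $N_j$ over $\PP^1$ is a direct sum of a constant bundle
and one line bundle for each free coefficient of $\alpha'$. Of these
coefficients, $r-j$ are tied to a coefficient of $\beta$ by a factor
$c$. Likewise $(r+3-j)-(n-3+j)$ are tied to a coefficient of $\gamma$
by a factor $c^{-1}$. Each tie lowers the degree of the line bundle by
one. So $\PP(N_j)$ has degree $2r-n+6-3j$, and the total is
$8(2r-n+6)-36$.
\end{proof}

\subsection{The vertical components}
\begin{para}
We now reuse the letters $\beta,\gamma,\delta$. Let $W_\lambda$ be the
scheme of triples of polynomials, with $\deg\beta,\deg\gamma<n$ and
$\delta=u^n+\delta'$ monic of degree $n$, such that
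\[
\beta\gamma+\lambda u^h\equiv0\bmod\delta .
\]
Let $b$ be the coefficient of $u^3$ in $\beta$. Let $L\subset W_\lambda$
be the line $(\beta,\gamma,\delta)=(bu^3,0,u^n)$, and let $J$ be its
ideal. Let $V_\lambda$ be the degree of the part of $E(L,W_\lambda)$
lying over $b=0$.

In \eqref{eq:Xtilde}, eliminate $\alpha$, and divide $\gamma$ by
$\delta^*$ with remainder. This identifies that chart with the product
of $W_1$ and an affine space. The coordinates of the affine space are
$c+b$ and the coefficients of the quotient. The fibre over $A_0$
becomes $L\times\{0\}$. Hence, by Lemma~\ref{lem:horizontal},
\begin{equation}\label{eq:total}
\mu_\sigma(\rbar)=16r-8n+12+V_1 .
\end{equation}
\end{para}

\begin{para}\label{para:W0}
For $0\le j\le n$, let $W^j$ be the space of quadruples
$(P,Q,\beta,\gamma)$, where $P$ and $Q$ are monic of degrees $j$ and
$n-j$, and $P\mid\beta$, $Q\mid\gamma$. It is an affine space of
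dimension $2n$. Setting $\delta=PQ$ gives a finite surjection
$\coprod_jW^j\to W_0$. Where $\delta$ has distinct roots $t_l$, the
equations of $W_0$ are \'etale locally $\beta(t_l)\gamma(t_l)=0$. So
$W_0$ is a reduced complete intersection, and the surjection is
birational.
\end{para}

\begin{lem}\label{lem:degenerate}
We have $V_1=V_0$.
\end{lem}
\begin{proof}
The $W_\lambda$ form a flat family $W$ over $\A^1$. For
$\lambda\neq0$ they are all isomorphic, by rescaling $\gamma$. Since
$h\ge6n$, the remainder of $u^h$ modulo $\delta$ has coefficients in
$J^6$. Taking initial forms as in Lemma~\ref{lem:horizontal}, we see
that over $b\neq0$ the normal cone of $L$ is given by
$u^{n-3}\mid\gamma$ and $u^n\mid\delta'\gamma$. In particular it is
independent of $\lambda$ there.

We claim that the normal cone of $L\times\A^1$ in $W$ has fibre of
dimension at most $2n$ over $b=\lambda=0$. Granting this, the
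exceptional divisor has no component inside $\lambda=0$. So on the
blow-up, the divisor of $\lambda$ is the strict transform of $W_0$, and
it meets the exceptional divisor properly. By
\cite[Theorem 2.4]{Ful}, the cycle $E(L,W_0)$ is then the limit of the
cycles $E(L,W_\lambda)$. The horizontal parts are constant, so the
vertical parts have the same degree.

To prove the claim, represent a direction in the fibre by an
$\F[[t]]$-point of $W$ centred at $b=\lambda=0$, on which $J$ is
generated by some $\epsilon\neq0$. The direction is obtained by
dividing the generators of $J$ by $\epsilon$ and reducing modulo $t$.
We denote this operation by a bar. We have
$\beta\gamma\equiv0\bmod(\delta,\epsilon^6)$.

If $\epsilon\mid b$, then $\bar\beta$ is defined and
$u^n\mid\bar\beta\bar\gamma$. Such directions lie in a cone of
dimension at most $2n$. So do the directions with
$u^{n-1}\mid\bar\gamma$.

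In the remaining case, Weierstrass preparation shows that $\beta$ and
$\gamma$ are unit multiples of $bP$ and $\epsilon Q$ in $\F[[t,u]]$.
Here $P$ and $Q$ are distinguished polynomials, with $\deg P=3$ and
$\deg Q\le n-2$. As $b\mid\epsilon$, we get
$PQ\equiv0\bmod(\delta,\epsilon^4)$. So modulo $\epsilon^4$, either
$PQ\equiv\delta$, or $PQ\equiv(u-s)\delta$ for some $s\in t\F[[t]]$. In
the second case $\epsilon^2$ divides $P(s)$ or $Q(s)$, and we subtract
that constant from $P$ or $Q$.

In both cases we can therefore change $\beta,\gamma,\delta$ by
multiples of $\epsilon^2$ so that $\delta\mid\beta\gamma$. This does
not change the direction. Hence the direction lies in the normal cone
of $L$ in $W_0$, which has dimension $2n$.
\end{proof}

\begin{para}
Let $P$ be the universal monic polynomial of degree $j\ge1$, over
$\A^j$. For $s\ge j$, let $I_s$ be the ideal generated by the
coefficients of the remainder of $u^s$ modulo $P$. Let $H_l$ be the
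complete symmetric polynomial of degree $l$ in the roots of $P$.
Expanding $u^s/P$ in powers of $u^{-1}$ gives
\[
I_s=(H_{s-j+1},\dots,H_s).
\]
This is a weighted homogeneous complete intersection supported at the
origin $P=u^j$, of colength $\binom sj$. The maximal ideal of the origin
is $\m=I_j$, and $I_{s+s'}\subset I_sI_{s'}$.

For $1\le a\le j\le3$, let $e_{j,a}$ be the colength at the origin of
the ideal generated by $a$ general elements of $I_n$ and $j-a$ general
elements of $I_3$. These are mixed multiplicities
\cite[\S1.6.B]{Laz}, and $e_{j,j}=\binom nj$.
\end{para}

\begin{lem}\label{lem:V0}
We have $V_0=2^n-1+e_{2,1}+e_{3,1}+e_{3,2}$.
\end{lem}
\begin{proof}
By \ref{para:W0}, we may compute on each $W^j$ and add. As coordinates
on $W^j$, take the coefficients of $P$, those of $\gamma/Q$, and those
of $u^j,\dots,u^{n-1}$ in $\beta$ and $\delta$. Apart from the
coefficients of $P$, and $b$ when $j\le3$, these coordinates lie in
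$J$. Setting the ones in $J$ to zero does not change the degree. The
ideal $J$ then becomes $I_n$ if $j>3$, and $I_n+bI_3$ if $1\le j\le3$.
The contribution is $\binom nj$ if $j>3$, and it is $0$ if $j=0$.

Suppose that $1\le j\le3$. Choose a normal projective modification
$Z\to\A^j$ on which $I_n$ and $I_3$ become invertible, say
$\cO(-D')$ and $\cO(-D)$. Since $I_n\subset\m I_3$, the divisor $D'-D$
is effective, with the same support as $D'$.

On $Z\times\A^1$, blowing up $I_n+bI_3$ amounts to blowing up
$(D'-D)\times\{0\}$. Above each component of $D'\times\{0\}$ we get the
$\PP^1$-bundle of quotients of $\cO(-D')\oplus\cO(-D)$. At its generic
point the blow-up is smooth over $Z$, and the ideal is generated by
$I_n$. So the vertical cycle is this $\PP^1$-bundle over the divisor
$D'$, and its degree is
\[
\sum_{a=1}^jD'\cdot(-D')^{a-1}\cdot(-D)^{j-a}=\sum_{a=1}^je_{j,a}.
\]
Summing over $j$ gives the result.
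\end{proof}

\begin{lem}\label{lem:mixed}
We have
\[
e_{2,1}=n-1,\qquad e_{3,1}=\lfloor n/3\rfloor,\qquad
e_{3,2}=\frac{(n-1)(n-2)+N_p(n)}6 .
\]
\end{lem}
\begin{proof}
For $j=3$ we have $I_3=\m$, so $e_{3,1}$ is the order of $I_n$ at the
origin. We have $I_n\subset\m^{\lfloor n/3\rfloor}$, and restricting to
the line $P=u^3-s$ shows that this exponent is exact.

To compute $e_{j,j-1}$, pass to the space of ordered roots of $P$. This
multiplies colengths by $j!$. A general set of $j-1$ elements of $I_n$
may be taken to be $H_l+c_lH_n$ for $n-j<l<n$, with constants $c_l$.
Their initial forms $H_l$ all vanish exactly when $u^n$ is constant
modulo $P$. As $p\nmid n$, this locus consists of the lines spanned by
the tuples $(\zeta_1,\dots,\zeta_j)$ of distinct $n$th roots of unity.
There are $(n-1)\cdots(n-j+1)$ such lines, which is the B\'ezout
number. So our $j-1$ elements define a reduced curve, with one smooth
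branch at the origin tangent to each line. Then $j!\,e_{j,j-1}$ is the
sum of the orders of $I_3$ along the branches.

If $j=2$, then $I_3=(H_2,H_3)$. Since $3\nmid n$, we have
$\zeta_1^3\neq\zeta_2^3$, so $H_2(\zeta_1,\zeta_2)\ne0$. Every order is
$2$, and $e_{2,1}=n-1$.

If $j=3$, then $I_3$ is generated by the elementary symmetric
polynomials. The order is $1$ unless $\zeta_1+\zeta_2+\zeta_3=0$, which
happens on $N_p(n)$ branches. On those branches the second elementary
symmetric polynomial of the $\zeta_l$ is nonzero, since otherwise the
$\zeta_l^3$ would all be equal. So the order there is exactly $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
For $n$ prime to $3$ we have
\[
\frac{(n-1)(n-2)}6+\Bigl\lfloor\frac n3\Bigr\rfloor=\Bigl\lfloor\frac{n(n-1)}6\Bigr\rfloor .
\]
So Lemmas~\ref{l
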